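# The critical temperature of the weakly anisotropic 2D classical Heisenberg model

Claude

*Autonomous unpublished manuscript*

**Abstract.** The isotropic Heisenberg model on $\mathbb Z^2$ is massive at every temperature, yet an arbitrarily small easy-axis anisotropy, or an arbitrarily weak coupling between layers, makes it order at low temperature. Renormalization arguments from the 1970s predict that a perturbation of size $\delta$ puts the transition at $T_c\sim 4\pi/\log(1/\delta)$. We prove this law, constant included, in both cases. For an easy-plane anisotropy, we prove exponential decay up to the conjectured position of the BKT line. The main tool is a version of Polyakov's flow valid for all symmetric states of almost minimal free energy. It yields large deviation estimates, which allow us to go past the scale at which the flow becomes singular.

## 1. Introduction

### Classical Heisenberg model.

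On the torus $\mathbb T=(\mathbb Z/2^k\mathbb Z)^2$, consider spins $\sigma_x\in\mathbb S^2$ with law proportional to
$$\exp\Big(\beta\sum_{x\sim z}\big(\sigma^1_x\sigma^1_z+\sigma^2_x\sigma^2_z+\lambda\,\sigma^3_x\sigma^3_z\big)\Big)\prod_x d\sigma_x .\tag{1.1}$$
There are three regimes.

- $\lambda=1$ (isotropic). Polyakov [Pol] predicted exponential decay at every $\beta$. Aru, Garban and Sepúlveda [AGS] proved that the local fluctuations are those of a vectorial GFF, and gave a counterexample to a step in the objection of Patrascioiu and Seiler. The prediction has now been proved in [OAI1] and in [DHY].
- $\lambda>1$ (easy axis). There is Ising-type order at low temperature [Mal, FL].
- $0\le\lambda<1$ (easy plane). There is a BKT phase, by Garban and de Montgolfier [GM].

### Renormalization and the phase diagram.

Polyakov's argument is quantitative. It says that the effective inverse temperature at distance $\ell$ is $\beta-\frac1{2\pi}\log\ell$, so that order is lost at distance about $e^{2\pi\beta}$. A perturbation of size $\delta$ is felt at distance $\delta^{-1/2}$. The transition should therefore occur at $\delta\approx e^{-4\pi\beta}$. This is the standard explanation of magnetism in thin films and layered materials [Kho, KS, HT, BM].

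For the Heisenberg model, the closest rigorous result is due to Pei [Pei], who proves exponential decay for $|\lambda-1|\le e^{-C\beta^2}$ and lists the line $e^{-4\pi\beta}$ as conjectural. More is known for the $O(4)$ model. Its mass is determined in [OAI2], and [Pei] uses estimates from there to obtain decay up to the predicted threshold.

### Main results.

Call a model *massive* if $\mathbb E[\sigma_0\cdot\sigma_x]\le Ce^{-c|x|}$ uniformly over all large tori. Call it *ordered* if $\mathbb E\big|\,|\mathbb T|^{-1}\sum_x\sigma_x\big|^2$ stays bounded away from zero as the torus grows.

**Theorem 1.1.** *Let $\eta>0$ and let $\beta$ be large enough.*

*(i) If $|\lambda-1|\le e^{-(4\pi+\eta)\beta}$, the model (1.1) is massive.*

*(ii) If $\lambda-1\ge e^{-(4\pi-\eta)\beta}$, it is ordered.*

Our second result concerns the isotropic model on $(\mathbb Z/2^k\mathbb Z)^3$ with coupling $\beta$ inside each horizontal layer and $\beta J$ between layers.

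**Theorem 1.2.** *Let $\eta>0$ and let $\beta$ be large enough. The layered model is massive if $0\le J\le e^{-(4\pi+\eta)\beta}$, and ordered if $e^{-(4\pi-\eta)\beta}\le J\le1$.*

The massive halves come from the following estimate.

**Theorem 1.3.** *In any infinite volume limit of (1.1) with $\lambda=1$, the correlation length along an axis and the susceptibility satisfy $\xi=e^{(2\pi+o(1))\beta}$ and $\chi=e^{(4\pi+o(1))\beta}$ as $\beta\to\infty$.*

All three rest on a robust form of Polyakov's flow. Put $\ell(t)=e^{2\pi\beta t}$. A family $(\nu_\beta)$ of translation invariant measures on $(\mathbb S^2)^{\mathbb Z^2}$ is *$t$-regular* if its isotropic free energy per site exceeds the minimum by at most $\ell(t)^{-2}$. Let $A_\ell$ be the average over horizontal translations by at most $\ell$. The spin stiffness $K(B)$ of a square $B$ is defined in Section 5.1.

**Theorem 1.4.** *Let $(\nu_\beta)$ be $t'$-regular and invariant under the symmetries of $\mathbb Z^2$, and let $0<t<\min(t',1)$. Put $S=A_{\ell(t)}\sigma$. Then, in $L^2$ as $\beta\to\infty$,*
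$$|S|\to1-t,\qquad A_{\ell(t)}(\sigma\sigma^T)-\tfrac13I-(1-t)\big(SS^T-\tfrac13|S|^2I\big)\to0 .$$
*Moreover, $\mathbb E K(B)\le(2(1-t)+o(1))\beta$ if $B$ has side $e^{\sqrt\beta}\ell(t)$.*

*Remark 1.* It is asked in [AGS, Section 5] how far the GFF description extends. By Theorem 1.4, spins stay aligned exactly over distances $e^{o(\beta)}$.

*Remark 2.* We do not prove that $\lambda\le1-e^{-(4\pi-\eta)\beta}$ implies a BKT phase. Also, a continuum limit of the isotropic model is constructed in [OAI3], and sharper forms of Theorem 1.3 may well follow from that construction. We use no result of [OAI1, OAI2, OAI3, DHY, Pei].

*Remark 3.* Several ideas are borrowed. Section 3 extends Gaussian domination [FSS], and Section 4 uses a form of the Falk–Bruch inequality [DLS]. Section 5 plays two variational principles against each other, as in homogenization [KV, AKM], on the cable graph used in [AGS]. That non-commuting rotations lower the stiffness, and that this can be iterated, comes from [OAI1, OAI2].

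## 2. Setup and preliminaries

### 2.1. Notations.

Integer parts are omitted, and $o(1)$ refers to $\beta\to\infty$. We write $F\doteq G$ if $\|F-G\|_2\to0$. For numbers or symmetric matrices, $F\preceq G$ means that the positive part of $F-G$ tends to $0$ in $L^2$. We set $\Lambda=e^{\sqrt\beta}$ and call *negligible* a quantity which is $O(\Lambda^{-c})$ for some $c>0$.

Unless stated otherwise, $\lambda=1$. For a square $B$, $\mathbb E_B$ is the Gibbs expectation in $B$ given the spins outside, and $3B$ is the concentric square of triple side. The variance of a vector is the sum of the variances of its coordinates.

### 2.2. States of almost minimal free energy.

Let $\mathfrak h(\nu)$ be the excess free energy of $\nu$, that is, its specific relative entropy with respect to the isotropic model. We use three standard facts; see [Geo, Chapter 15].

- **(E1)** If $D$ is bounded and local, and $\mathbb E\exp\sum_{x\in R\mathbb Z^2}D(x)\le1$ on all large tori, then $\mathbb E_\nu D\le R^2\mathfrak h(\nu)$.
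- **(E2)** A limit of translation invariant torus measures with densities at most $e^{h|\mathbb T|}$ with respect to the isotropic model has $\mathfrak h\le h$.
- **(E3)** Resampling a square $B$ of side $b$ according to $\mathbb E_B$ changes the restriction of $\nu$ to $3B$ by at most $Cb\sqrt{\mathfrak h(\nu)}$ in total variation.

The first is the variational principle and the second is semicontinuity of entropy. For the third, tile the plane by copies of $3B$, and use the chain rule, convexity and Pinsker's inequality.

### 2.3. Ward identities.

For a $1$-form $\alpha$, define the current $j(\alpha)=\beta\sum_{x\sim z}\alpha(x,z)\,\sigma_x\times\sigma_z$. Let $X^a_x$ generate the rotation of $\sigma_x$ about $e_a$, and put $X^a_u=\sum_xu(x)X^a_x$. For $u$ supported in $B$, integration by parts gives
$$\mathbb E_B[X_u^aF]=\mathbb E_B[F\,j^a(\nabla u)],\qquad \mathbb E_B|j(\nabla u)|^2=2\beta\sum_{x\sim z}(\nabla u)^2\,\mathbb E_B[\sigma_x\cdot\sigma_z].\tag{2.1}$$
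If $Q$ has side $b$ and $3Q\subset B$, then for any $v$,
$$\mathbb E_B\operatorname{Var}_Qj(\nabla v)\le C\beta b^2\sup_{3Q}|\nabla v|^2 .\tag{2.2}$$
Indeed, only the edges touching $Q$ matter, so we may subtract a constant from $v$, cut it off inside $3Q$ and apply (2.1).

### 2.4. Classical inequalities.

For three-component ferromagnets whose first two components have the same couplings, monomials have nonnegative means, and [Dun, KPV]
$$\operatorname{Cov}(\sigma^3_x\sigma^3_y,\sigma^3_z\sigma^3_w)\ge0\ge\operatorname{Cov}(\sigma^3_x\sigma^3_y,\sigma^1_z\sigma^1_w).\tag{2.3}$$

We use the chessboard estimate [FL] in this form. Tile the torus by $n$ closed dyadic blocks and fix a reflection invariant block event. If it occurs in all blocks with probability $p^n$, then it occurs in $k$ given blocks with probability at most $p^k$.

Finally, Gaussian domination [FSS] says that for $\lambda\ge1$ and $\sum f=0$, each $\sum_xf(x)\sigma^a_x$ is sub-Gaussian with variance $\beta^{-1}\langle f,(-\Delta)^{-1}f\rangle$. The same holds for the layered model with its weighted Laplacian.

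## 3. Gaussian domination for nonlinear observables

In Sections 3 to 5, $\nu$ is $t'$-regular and $0<t<\min(t',1)$. For a polynomial $X$, let $\|X\|$ be the sum of the absolute values of its coefficients. Gradients are taken in the ambient space.

**Proposition 3.1.** *Let $X$ be a real polynomial in the spins of a horizontal interval of length at most $\ell(t)e^{o(\beta)}$, and let $X_n$ be its translate to row $n$. Let $1\le \ell\le\ell(t)e^{o(\beta)}$. Assume that $\deg X$, $\|X\|$ and $\ell\max_{y,a}\|\partial X/\partial\sigma^a_y\|$ are $O(1)$. Let $g:\mathbb Z\to\mathbb R$ have total variation $O(1)$ and be supported in an interval of length $O(\ell)$. Then*
$$\mathbb E_\nu\Big(\sum_ng(n)(X_{n+1}-X_n)\Big)^2\le\frac{\|g\|_2^2}\beta\,\mathbb E_\nu|\nabla X|^2+O(\beta^{-2}).$$
*The same holds with rows and columns exchanged.*

*Proof.* Let $\sigma,\sigma'$ be the spins of the interval in two consecutive rows, and $\Delta X=X(\sigma')-X(\sigma)$. Consider the Fock space in which the monomials $z^\alpha$ are orthogonal with squared norms $\alpha!\beta^{-|\alpha|}$. The vectors $e_\sigma(z)=e^{\beta\sigma\cdot z}$ satisfy $\langle e_\sigma,e_{\sigma'}\rangle=e^{\beta\sigma\cdot\sigma'}$. The operator $\mathcal A=X(\beta^{-1}\partial_z)-X(z)$ is antisymmetric on polynomials times exponentials.

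Define $p_j$ by $\langle e_\sigma,\mathcal A^je_{\sigma'}\rangle=p_j(\sigma,\sigma')e^{\beta\sigma\cdot\sigma'}$. Then $p_0=1$ and
$$p_{j+1}=\Delta X\,p_j+\sum_{\alpha\ne0}\frac{\beta^{-|\alpha|}}{\alpha!}\,\partial^\alpha X(\sigma')\,\partial_\sigma^\alpha p_j .$$
Hence $p_j=(\Delta X)^j+O(1/\ell)$ for each fixed $j$. Moreover $p_1=\Delta X$ and $p_2=(\Delta X)^2-\Gamma$, where
$$\Gamma=\beta^{-1}\nabla X(\sigma)\cdot\nabla X(\sigma')+O(\beta^{-2}\ell^{-1}).$$

Put $\theta_0=e^{-(t'-t)\beta}$, and fix $q$ independent of $\beta$ with $\theta_0^{q-2}\le1/\ell$. For $\theta=O(\theta_0)$, let $U_\theta=\sum_{j\le q}(\theta\mathcal A/2)^j/j!$. As $U_\theta^*=U_{-\theta}$, we get, uniformly on the spheres,
$$\langle U_\theta e_\sigma,U_\theta e_{\sigma'}\rangle=e^{\beta\sigma\cdot\sigma'+O(|\theta|^3/\ell)},\qquad \langle U_{-\theta}e_\sigma,U_\theta e_{\sigma'}\rangle=e^{\beta\sigma\cdot\sigma'+\theta\Delta X-\theta^2\Gamma/2+O(|\theta|^3/\ell)} .$$

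On a torus with $L$ rows, take disjoint horizontal translates $w$ of the interval, and numbers $\theta_{w,n}$. Let $R_n^\pm$ map a function $f$ of a row to $\int f(\sigma)\,(\bigotimes_wU_{\pm\theta_{w,n}})e_\sigma\,d\sigma$, where $d\sigma$ includes the horizontal Boltzmann weight. Hölder's inequality for Schatten norms gives
$$\operatorname{tr}\prod_n(R_n^-)^*R_n^+\le\prod_{n,\pm}\Big(\operatorname{tr}\big((R^\pm_n)^*R_n^\pm\big)^L\Big)^{1/2L}.$$
Inserting the two kernels above and dividing by the partition function, we obtain
$$\mathbb E\exp\sum_{w,n}\Big(\theta_{w,n}\Delta X_{w,n}-\tfrac12\theta_{w,n}^2\Gamma_{w,n}-C|\theta_{w,n}|^3/\ell\Big)\le1 .$$

Tile the torus by dyadic squares of side $R=\ell(t)e^{o(\beta)}$, each containing a copy of $Y=\sum g(n)(X_{n+1}-X_n)$. In each square take $\theta_{w,n}=\pm\theta_0g(n)$, and average over independent signs. Then (E1) applies to
$$D=\log\cosh(\theta_0Y)-\tfrac12\theta_0^2\sum_n g(n)^2\Gamma_n-C\theta_0^3 .$$
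Summation by parts shows that $Y=O(1)$. Therefore $\mathbb E_\nu Y^2\le\|g\|_2^2\,\mathbb E_\nu\Gamma+C\theta_0+2R^2\mathfrak h(\nu)\theta_0^{-2}$, and the last two terms are exponentially small. $\square$

## 4. Block spins fluctuate at most at Polyakov's rate

The goal of this section is to apply Proposition 3.1 to a block spin which is averaged and projected back to the sphere many times.

Fix a large integer $m$. Put $\varepsilon=t/m$, $\ell_i=\ell(i\varepsilon)$, $z_i=1-i\varepsilon$, $A_0=\mathrm{Id}$ and $A_i=A_{\ell_i}$ for $1\le i\le m$. We let $\beta\to\infty$ first and $\varepsilon\to0$ afterwards. Constants $C$ may depend on $t$ but not on $\varepsilon$.

### 4.1. Averages as conditional expectations.

A *block observable* is built from the coordinates of $\sigma_x$ by a fixed finite sequence of operations. Each operation is either one of the $A_i$, or composition with a smooth function independent of $\beta$. Replacing these functions by polynomials approximates the observable uniformly in $\beta$ and in the spins.

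A block observable is *$i$-slow* if it is a smooth function of observables $A_jF$ with $j\ge i$. For such a $W$,
$$|W(x+e_1)-W(x)|+|\partial W(x)/\partial\sigma_y|\le C_W/\ell_i .\tag{4.1}$$
We write $A^v$ and $F^v$ for the versions built with vertical averages.

**Lemma 4.1.** *Let $F$ be a block observable and $\ell\le\ell(t)e^{o(\beta)}$.*

*(a) $F\doteq F^v$.*

*(b) $A_\ell F(x)\doteq A_\ell F(0)$, uniformly in $|x|=O(\ell)$.*

*(c) The spectral measure of $y\mapsto F(y,0)$ gives mass $o(1)$ to $\{1/\ell\le|p|\le e^{o(\beta)}/\ell\}$.*

*Proof.* We may assume that $F$ is polynomial. For vertical $x$, (b) is Proposition 3.1 with $g$ an indicator function. So if $F\doteq F^v$, then
$$A_\ell F\doteq A_\ell^vA_\ell F\doteq A_\ell A^v_\ell F^v\doteq A^v_\ell F^v .$$
This proves (a) by induction, and then (b) for horizontal $x$.

For (c), let $D_j$ be the average over $[0,2^j)^2$. Then $\mathbb E(D_jF)^2-\mathbb E(D_{j+1}F)^2$ is the sum of the second moments of three Haar coefficients. Two of them are vertical gradients and contribute $O(1/\beta)$ by Proposition 3.1. So does the third once $F$ is replaced by $F^v$. By Bessel's inequality, this replacement costs $o(1)$ in total over all $j$. Hence $\mathbb E(D_jF)^2$ drops by $o(1)$ over $o(\beta)$ values of $j$.

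As in (b), $D_jF$ may be replaced by the average over $[0,2^j)\times\{0\}$. The squared Fourier multiplier of that average is $\prod_{k<j}\cos^2(2^{k-1}p)$, which decreases in $j$, and (c) follows. $\square$

In particular, for $i$-slow $W$ and $j\le i$,
$$A_i(WF)\doteq W A_iF,\qquad\mathbb E[WA_iF]=\mathbb E[WF]+o(1),\qquad A_iA_jF\doteq A_iF .$$
We will use these rules without comment.

### 4.2. A conditional infrared bound.

Let $\varphi:\mathbb R^3\to\mathbb R^3$ be smooth and rotation equivariant, with $|\varphi|\le1$ and $\varphi(a)=a/|a|$ for $|a|\ge\frac12$. Define
$$a_0=\sigma,\qquad s_i=\varphi(a_i),\qquad a_i=A_is_{i-1},\qquad P_i=I-s_is_i^T,$$
$$C_i=A_i(s_{i-1}s_{i-1}^T)-a_ia_i^T,\qquad M_i=\nabla\varphi(a_0)^T\cdots\nabla\varphi(a_i)^T .$$

**Proposition 4.2.** *For $1\le i\le m$, we have $C_i\preceq\varepsilon A_i(M_{i-1}^TM_{i-1})$.*

*Proof.* It suffices to show that for every $i$-slow vector $w$,
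$$\mathbb E\big(w\cdot(s_{i-1}-a_i)\big)^2\le\varepsilon Z+o(1),\qquad Z:=\mathbb E|M_{i-1}w|^2 .\tag{4.2}$$
Indeed, we may then let $w$ approximate uniformly the columns of the positive part of $C_i-\varepsilon A_i(M_{i-1}^TM_{i-1})$. By $C^1$ approximation, we may assume in (4.2) that $\varphi$ and $w$ are polynomial. Put $H=w\cdot s_{i-1}$.

**Step 1: reduction to reflection positive states.** Inequality (4.2) reads $\mathbb E_\nu V\le o(1)$, where $V$ is a bounded local function of a single row. Take $t<t_1<t'$ and $h=\ell(t_1)^{-2}$. Let $\nu'$ be a torus limit of the isotropic model tilted by $\exp(h\sum_xV(x))$. It maximizes $h\mathbb E V-\mathfrak h$. Hence $\mathfrak h(\nu')=O(h)$ and
$$\mathbb E_\nu V\le\mathbb E_{\nu'}V+\mathfrak h(\nu)/h=\mathbb E_{\nu'}V+o(1).$$
So we may replace $\nu$ by $\nu'$. Its row-to-row transfer matrix is positive semidefinite. Thus for each real local row observable $X$, there is a positive measure $\varpi$ with $\mathbb E[X_0X_n]=\int_{[0,1]}\rho^{|n|}\,d\varpi(\rho)$.

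**Step 2: gradients.** Let $k\in I:=[\Lambda/\ell_i,\,1/(\Lambda\ell_{i-1})]$. Let $f$ be supported in an interval of length $O(1/k)$ and have total variation $O(k)$. We claim that
$$\mathbb E\Big|\nabla\sum_yf(y)H(y,0)\Big|^2=Z\|f\|_2^2+o(k).\tag{4.3}$$
By (4.1), the derivatives falling on $w$ have total squared norm $O(1/\ell_i)=o(k)$. The others give the field
$$\nabla\varphi(a_0)^TA_1\nabla\varphi(a_1)^T\cdots A_{i-1}\nabla\varphi(a_{i-1})^T(fw).$$
Going from right to left, each $A_j$ acts on $f$ times a $j$-slow observable. Since $k\ell_j\to0$, it can be dropped at a cost $o(\sqrt k)$ in norm. This proves (4.3).

**Step 3: one scale.** Fix a real $\psi\in C_c^\infty(\mathbb R)$ with $\int_0^\infty p|\hat\psi(p)|^2dp=1$. Put $f_k(y)=\psi(k(y+1))-\psi(ky)$ and $X=\sum f_k(y)H(y,0)$. For a large constant $D$, let $n_-=1/(Dk)$ and $n_+=D/k$. For small $k$ and all $\rho\in[0,1]$,
$$1-\frac CD\le\frac{1-\rho^{n_-}}{2kn_-}+\frac k4\sum_{|n|<n_+}\Big(1-\frac{|n|}{n_+}\Big)\rho^{|n|}.$$
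To see this, write $\rho=e^{-kx}$. For $x\in[\frac14,4]$, the right side is $\frac x2+\frac1{2x}+O(1/D)$. For larger $x$ the first term suffices, and for smaller $x$ the second does, by monotonicity. Integrating against $\varpi$ gives
$$\Big(1-\frac CD\Big)\mathbb EX^2\le\frac{\mathbb E(X_{n_-}-X_0)^2}{4kn_-}+\frac{kn_+}4\,\mathbb E\Big(\frac1{n_+}\sum_{n=1}^{n_+}X_n\Big)^2 .\tag{4.4}$$
By Proposition 3.1 and (4.3), the first term is at most $(Z\|\psi'\|_2^2+o(1))/4\beta$.

In the second term, replace $H$ by $H^v$. The variable being squared is then a horizontal gradient of the column observable $n_+^{-1}\sum_nH^v(y,n)$, tested against $\psi(k\,\cdot)$. The vertical versions of the same two results bound this term by $(Z\|\psi\|_2^2+o(1))/4\beta$.

**Step 4: all scales.** Integrate (4.4) over $I$ against $dk/k$, which has mass $(2\pi\varepsilon+o(1))\beta$. The integrated second term is a quadratic form in $H$ whose Fourier multiplier is $O(D)$. So the replacement of $H$ by $H^v$ costs $o(1)$ in total.

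The multiplier $\int_I|\hat f_k(p)|^2dk/k$ of the left side tends to $1$ uniformly on $\Lambda^2/\ell_i\le|p|\le1/(\Lambda^2\ell_{i-1})$. By Lemma 4.1(c) and $H\doteq A_{i-1}H$, this band has spectral mass $\mathbb E(H-A_iH)^2+o(1)$. Hence
$$(1-C/D)\,\mathbb E(H-A_iH)^2\le\tfrac\pi2\big(\|\psi'\|_2^2+\|\psi\|_2^2\big)\varepsilon Z+o(1).$$
Let $D\to\infty$ and let $\hat\psi$ concentrate at $\pm1$. Both squared norms tend to $1/\pi$, which gives (4.2). $\square$

**Corollary 4.3.** *For small $\varepsilon$ and $1\le i\le m$,*
$$1-|a_i|^2\preceq C\varepsilon,\quad C_i\preceq\Big(\frac\varepsilon{z_i}+C\varepsilon^2\Big)I,\quad s_i^TC_is_i\preceq C\varepsilon^2,\quad A_i(M_i^TM_i)\preceq\Big(\frac1{z_i}+C\varepsilon\Big)P_i .$$

*Proof.* Suppose that $|s_{i-1}|\doteq1$ and $A_{i-1}(M_{i-1}^TM_{i-1})\preceq\kappa_{i-1}P_{i-1}$, as holds for $i=1$ with $\kappa_0=1$. Suppose also that $x=\varepsilon\kappa_{i-1}\le\frac16$. We have $A_iP_{i-1}=I-a_ia_i^T-C_i$, so Proposition 4.2 gives $C_i\preceq x(I-a_ia_i^T)$. Thus $1-|a_i|^2\doteq\operatorname{tr}C_i\preceq3x$, $|s_i|\doteq 1$ and $s_i^TC_is_i\preceq3x^2$.

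Since $\nabla\varphi(a_i)\doteq P_i/|a_i|$,
$$A_i(M_i^TM_i)\preceq\kappa_{i-1}\frac{P_i-P_iC_iP_i}{1-\operatorname{tr}C_i}\preceq\kappa_{i-1}(1+x+18x^2)P_i=:\kappa_iP_i .$$
Here we used that $\operatorname{tr}C_i-v^TC_iv\preceq x+3x^2$ for unit vectors $v\perp s_i$. This recursion is an Euler scheme for $\kappa'=\kappa^2$, so $\kappa_i=1/z_i+O(\varepsilon)$. $\square$

From now on, $1/|a_i|$ stands for a smooth function equal to it when $|a_i|\ge\frac12$. Algebraic identities are meant on the event that all the $s_i$ are unit vectors, whose probability tends to $1$.

## 5. The stiffness decreases at Polyakov's rate

In this section we prove Theorem 1.4. We first bound the stiffness by a variational problem. We then build test fields for it, and show that they are almost optimal.

### 5.1. Stiffness on the cable graph.

Let $B=\{1,\dots,b\}^2$, and view $\alpha\in\mathbb R^2$ as a constant $1$-form on the edges touching $B$. The second derivative of the free energy under a twist, summed over the three axes, is
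$$\mathcal D_B(\alpha)=2\beta\sum\alpha(x,z)^2\,\mathbb E_B[\sigma_x\cdot\sigma_z]-\operatorname{Var}_Bj(\alpha).$$
Interpolate the spins along vertical edges by independent Brownian bridges in $\mathbb R^3$ with diffusivity $1/\beta$. Let $\Phi_y=\Phi_y(h)$ be the value in column $y$ at height $h$. For $T\in\mathbb R^3$, set
$$k_{B,h}(T)=\sup_G\sum_{y=1}^b\mathbb E_B\big[2(T\times\Phi_y)\cdot\nabla_yG-|\nabla_yG|^2\big].$$
Here $G$ ranges over smooth functions of $(\Phi_y)_y$ with polynomially bounded derivatives. Being the squared norm of a projection, $k_{B,h}$ is a nonnegative quadratic form.

Put $K^v(B)=\beta b^{-2}\int_0^{b+1}\operatorname{tr}k_{B,h}\,dh$. Define $K^h(B)$ in the same way with horizontal cables, and let $K=(K^v+K^h)/2$. This is a rotation invariant function of the boundary spins, with values in $[0,C\beta]$.

**Lemma 5.1.** *We have $\mathcal D_B(e_2)\le b^2K^v(B)$ and $\mathcal D_B(e_1)\le b^2K^h(B)$.*

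*Proof.* On a cable from $\sigma$ to $\sigma'$, let $\mathbf j=\beta\int(T\times\Phi)\cdot d\Phi$. Let $R_s$ be the rotations generated by $T$. By Girsanov's theorem, the bridge expectation of $\exp(s\mathbf j-\frac{s^2\beta}2\int|T\times\Phi|^2)$ is $\exp(\beta\sigma'\cdot(R_s\sigma-\sigma))$. So, given its endpoints, $\mathbf j$ has mean $\beta T\cdot(\sigma\times\sigma')$ and variance $\beta\,\mathbb E\int|T\times\Phi|^2-\beta(T\times\sigma)\cdot(T\times\sigma')$.

If $V$ is the sum of $\mathbf j$ over all vertical cables, it follows that
$$\mathcal D_B(e_2)=\sum_{T=e_1,e_2,e_3}\Big(\beta\int\sum_y\mathbb E_B|T\times\Phi_y|^2dh-\operatorname{Var}_BV\Big).$$
Reveal the field from bottom to top. By the Markov property, the unrevealed part of $V$ has conditional mean $\beta G_h(\Phi(h))$, where $G_h$ is admissible for noninteger $h$. The martingale of conditional means of $V$ has bracket $\beta\sum_y|T\times\Phi_y+\nabla_yG_h|^2dh$ between integer heights. Its expected integral is a lower bound on $\operatorname{Var}_BV$. Now take $G=-G_h$. $\square$

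Call a random field $\Xi(y)$ *null at height $h$* if $\sum_y\mathbb E_B[(\Xi(y)\times\Phi_y)\cdot\nabla_yG]=0$ for all $G$. In this case,
$$k_{B,h}(T)\le\sum_y\mathbb E_B|(T+\Xi(y))\times\Phi_y|^2 .\tag{5.1}$$
Also, if $Q\subset B$ is a square and the vector $\Omega$ depends only on the spins outside $Q$, conditioning gives
$$\sum_{y\text{ column of }Q}\mathbb E_B\big[2(\Omega\times\Phi_y)\cdot\nabla_yG-|\nabla_yG|^2\big]\le\mathbb E_Bk_{Q,h}(\Omega).\tag{5.2}$$

### 5.2. Mermin–Wagner variables.

Let $\Lambda^2\le r\le R/2\le e^{O(\beta)}$, and let $\|\cdot\|$ be the Euclidean or the supremum norm. Consider the profile
$$u(x)=\frac1{2\pi\beta}\log_+\frac R{\max(\|x\|,r)} .$$
Let $u_{y,n}$ be its translate centred at $(y,n+\frac12)$. It takes the same values on rows $n$ and $n+1$.

By (2.1) and direct Dirichlet energy estimates, $j(\nabla u)$ has the following two properties in $L^2(\mathbb E_B)$, as long as the supports lie in $B$.

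- **(P1)** It changes negligibly when $u$ is translated by $O(r/\Lambda)$.
- **(P2)** Its average over horizontal translations by at most $\Lambda R$ is negligible.

A *tiling* is a periodic array of squares of side $b$, called cells, separated by walls of width one.

**Lemma 5.2.** *Take a tiling with $\Lambda\le b\le r/\Lambda$, and assume that the support of $u=u_{y,n}$ lies in $B$ at distance at least $3b$ from its boundary. Let $\mathcal Q$ be the set of cells which lie in the annulus between radii $r$ and $R$ and avoid rows $n,n+1$. If $\mathcal G$ is generated by spins outside these cells, then*
$$\mathbb E_B\big|\mathbb E_B[j(\nabla u)\mid\mathcal G]\big|^2\le\sum_{Q\in\mathcal Q}\mathbb E_B\mathcal D_Q(\alpha_Q)+\text{negligible},$$
*where $\alpha_Q$ is the gradient of $u$ at a point of $Q$. Moreover, the sum of $\mathbb E_B\operatorname{Var}_Qj(\nabla u)$ over the other cells is negligible.*

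*Proof.* The cells are independent given their complement. So the left side is at most $\mathbb E_B|j(\nabla u)|^2-\sum_{Q\in\mathcal Q}\mathbb E_B\operatorname{Var}_Qj(\nabla u)$. Expand the first term by (2.1). The walls, the other cells, and the cells near which $u$ is not smooth carry a fraction $O(1/\Lambda)$ of the Dirichlet energy. Around each remaining cell, $|\nabla u-\alpha_Q|\le C|\alpha_Q|/\Lambda$. Both claims now follow from (2.2) and Cauchy–Schwarz. $\square$

### 5.3. Null fields from commutators.

Let $B$ have side $\Lambda^3R$. Its *bulk* is the set of points at distance at least $\Lambda^{5/2}R$ from the boundary. Fix a row $n$ of the bulk and a $\sigma$-field $\mathcal G_n$ of vertex spins containing rows $n$ and $n+1$. Define
$$\zeta(y)=\mathbb E_B[j(\nabla u_{y,n})\mid\mathcal G_n].$$

**Lemma 5.3.** *Let $U(y)\in\mathbb R^3$ be uniformly bounded smooth functions of row $n$ which satisfy (4.1) with $\Lambda^2R$ in place of $\ell_i$. There is a field $\Xi$, depending only on the vertex spins and bounded in $L^2$, which is null at every $h\in(n,n+1)$. In the bulk, up to an error negligible in $L^2$,*
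$$\Xi=U\times\zeta+u(0)\,U .$$

*Proof.* Choose $\chi\ge0$ supported in $[-\Lambda R,\Lambda R]$, with $\sum\chi^2=1$ and $|\nabla\chi|\le C(\Lambda R)^{-3/2}$. For $z$ at distance at least $\Lambda^2R$ from the sides, consider the symmetric kernel
$$c(y,y')=u_{y',n}(y,n)\,\chi(y-z)\chi(y'-z).$$
Let $X_y^a$ now rotate the whole cable from $(y,n)$ to $(y,n+1)$, endpoints included. Then $[X_y^T,X_{y'}^{T'}]=-\delta_{yy'}X_y^{T\times T'}$, and therefore
$$\sum_{y,y',a,a'}c(y,y')\;U(z)\cdot(e_a\times e_{a'})\;X_y^aX_{y'}^{a'}G=-u(0)\sum_y\chi(y-z)^2X_y^{U(z)}G .$$
Take expectations and integrate $X^a_y$ by parts, using (2.1) with the function $v_{y',z}(x)=u_{y',n}(x)\chi(x_1-z)$. The current may be conditioned on $\mathcal G_n$, since the cables depend on the vertex spins only through their endpoints. Summing over $z$, we obtain the null field
$$\Xi(y')=\sum_z\Big(\chi(y'-z)\,U(z)\times\mathbb E_B[j(\nabla v_{y',z})\mid\mathcal G_n]+u(0)\chi(y'-z)^2U(z)\Big)+O(u(0)\Lambda^{-2}).$$
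The last term collects the derivatives of $U(z)$. By (2.1), replacing $v_{y',z}$ by $\chi(y'-z)u_{y',n}$ has a negligible effect. So does replacing $U(z)$ by $U(y')$. $\square$

### 5.4. Proof of Theorem 1.4.

Let $k_n=\beta^{-1}\mathbb E_\nu K(B)$ for $B$ of side $\Lambda\ell_n$. With $|M|$ the Frobenius norm, define the duality gap
$$\Delta_n=\limsup_{\beta\to\infty}\big(k_n-4z_n+z_n^2\,\mathbb E|M_n|^2\big).$$
Taking $\Xi=0$ in (5.1) gives $\Delta_0\le0$. We will show that $\Delta_n\le C\varepsilon$.

Fix $1\le n\le m$ and resample such a square $B$. By (E3), the results of Section 4 remain valid at each point of $B$. Fix a row of the bulk, and let $\mathcal G$ be generated by this row and the next. For $1\le i\le n$, let $\zeta_i$ be the corresponding field for the Euclidean profile with $r=\Lambda^2\ell_{i-1}$ and $R=\ell_i/\Lambda^2$. For this profile, $u(0)\to\varepsilon$ and $\beta\|\nabla u\|_2^2\to\varepsilon$. The proof of Lemma 5.3 applies unchanged when the side of $B$ exceeds $\Lambda^3R$.

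Expectations below include an average over the bulk points of the row. All fields are bounded in $L^2$ and the row is much longer than $\ell_n$. So the operators $A_i$, $i\le n$, remain symmetric up to $o(1)$.

**Step 1: $\zeta_i$ is close to the increment of the block spin.** Apply Lemma 5.2 with cells of side $b=\Lambda\ell_{i-1}$. By (2.2), the form $\mathbb E_{3Q}\mathcal D_Q$ is bounded by $C\beta b^2$. By (E3), its mean can be computed under $\nu$ up to $o(\beta b^2)$, and that mean is isotropic by lattice symmetry. Lemma 5.1 thus gives
$$\mathbb E|\zeta_i|^2\le\varepsilon k_{i-1}+o(1).$$
The profile is constant on the support of $s_{i-1}$. So (2.1) and (4.1) give, for $i$-slow $W$,
$$\mathbb E[\zeta_i^a\,W s_{i-1}]=\varepsilon\,\mathbb E[W\,e_a\times a_i]+o(1).\tag{5.3}$$
Put $\rho_i=s_i\times s_{i-1}$ and $r_i=\zeta_i-z_i\rho_i$. By (5.3), $\mathbb E[\zeta_i\cdot\rho_i]=2\varepsilon\,\mathbb E|a_i|+o(1)$. By Proposition 4.2, $\mathbb E|\rho_i|^2\le\varepsilon\,\mathbb E|M_{i-1}|^2+o(1)$. Expanding the square,
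$$\mathbb E|r_i|^2\le\varepsilon\Delta_{i-1}+C\varepsilon^2+o(1).\tag{5.4}$$

**Step 2: transporting an axis across scales.** For $T\in\{e_1,e_2,e_3\}$, define $\Theta_n=T$ and
$$\Theta_{i-1}=\frac{(s_i\cdot s_{i-1})\Theta_i+\rho_i\times\Theta_i}{|a_i|},\qquad v_i=\Theta_i\times s_i,\qquad\gamma_i=s_i\times v_i .$$
The double cross product formula gives
$$|\Theta_{i-1}|\le\frac{|\Theta_i|}{|a_i|},\qquad v_{i-1}=\frac{P_{i-1}v_i}{|a_i|},\qquad\gamma_{i-1}=\frac{s_{i-1}\times v_i}{|a_i|}.$$
Hence $|\Theta_i|\preceq C$, $A_i\gamma_{i-1}\doteq\gamma_i$ and $v_0=M_n(T\times s_n)$. In particular, $\sum_T|v_0|^2=|M_n|^2$. By Corollary 4.3, the remainder $d_i=\Theta_{i-1}-\Theta_i-\rho_i\times\Theta_i$ satisfies $A_id_i\doteq0$ and $\|d_i\|_2\le C\varepsilon+o(1)$.

Let $U_i=-\frac{z_n}{z_{i-1}z_i}\Theta_i$, smoothly truncated so that $|U_i|\le C$ everywhere. Lemma 5.3 provides a null field $\Xi_i\doteq U_i\times\zeta_i+\varepsilon U_i$. Since $z_{i-1}-z_i=\varepsilon$,
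$$\frac{z_n}{z_{i-1}}\Theta_{i-1}-\frac{z_n}{z_i}\Theta_i\doteq\Xi_i+E_i,\qquad E_i:=\frac{z_n}{z_{i-1}}d_i-U_i\times r_i .$$
Telescoping, the field $Y=(T+\sum_i\Xi_i)\times\Phi$ satisfies
$$Y\doteq z_nv_0-\Big(\sum_iE_i\Big)\times\Phi .\tag{5.5}$$

**Step 3: the errors are orthogonal.** For $j>i$, (P1) and (4.1) give $A_iE_j\doteq E_j$. We also have $A_iE_i\doteq0$. For the part $U_i\times\zeta_i$, this follows from (P2) and (4.1), because $A_i-A_iA_{\ell_i/\Lambda}$ has negligible norm. The $E_i$ are therefore asymptotically orthogonal. Since $|\Phi|^2$ has conditional mean at most $2$ given the spins,
$$\|Y-z_nv_0\|_2^2\le C\sum_{i\le n}\big(\mathbb E|r_i|^2+\varepsilon^2\big)+o(1).\tag{5.6}$$

**Step 4: the cross term vanishes.** By (P1), $A_{i-1}\Xi_i\doteq\Xi_i$. Hence
$$\mathbb E[v_0\cdot(\Xi_i\times\Phi)]=\mathbb E[\gamma_0\cdot\Xi_i]+o(1)=\mathbb E[\gamma_{i-1}\cdot\Xi_i]+o(1).$$
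Now $\gamma_{i-1}$ is linear in $s_{i-1}$ with $i$-slow coefficients. So (5.3) gives
$$\mathbb E[\gamma_{i-1}\cdot(U_i\times\zeta_i)]=\varepsilon\sum_a\mathbb E\big[((e_a\times s_i)\times v_i)\cdot(U_i\times e_a)\big]+o(1)=-\varepsilon\,\mathbb E[\gamma_i\cdot U_i]+o(1).$$
This cancels the contribution of $\varepsilon U_i$. Consequently,
$$\sum_T\mathbb E[v_0\cdot Y]=\sum_T\mathbb E[\gamma_n\cdot T]+o(1)=2+o(1).$$

**Step 5: conclusion.** Averaging (5.1) over heights gives $k_n\le\sum_T\mathbb E|Y|^2+o(1)$. By Step 4, (5.6) and (5.4),
$$\Delta_n\le\limsup\sum_T\|Y-z_nv_0\|_2^2\le C\sum_{i\le n}(\varepsilon\Delta_{i-1}^++\varepsilon^2).$$
Gronwall's lemma yields $\Delta_n\le C\varepsilon$, and so $\|r_i\|_2\le C\varepsilon+o(1)$. From (5.6) and Corollary 4.3, we get $k_m\le2z_m+C\sqrt\varepsilon+o(1)$. This is the stiffness bound.

Next, $z_i\mathbb E|\rho_i|^2=\mathbb E[(\zeta_i-r_i)\cdot\rho_i]=2\varepsilon+O(\varepsilon^{3/2})+o(1)$. Since $\mathbb E|\rho_i|^2=\mathbb E\operatorname{tr}(P_iC_iP_i)+o(1)$, the upper bound of Corollary 4.3 is saturated. That is, $P_iC_iP_i=\varepsilon P_i/z_i$ up to $O(\varepsilon^{3/2})+o(1)$ in $L^1$. The same corollary gives $\mathbb E|s_{i-1}-s_i|^4\le C\varepsilon^2+o(1)$.

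For a spherical harmonic $f$ of degree $l$, Taylor's formula and $P_ia_i=0$ now give
$$A_if(s_{i-1})=\Big(1-\frac{l(l+1)\varepsilon}{2z_i}\Big)f(s_i)$$
up to the same error. Therefore $A_mf(\sigma)=(1-t)^{l(l+1)/2}f(s_m)$ up to $O(\sqrt\varepsilon)+o(1)$ in $L^1$. Take $l=1,2$ and let $\varepsilon\to0$. $\square$

## 6. Past the singular scale: the massive phase

### 6.1. The isotropic model.

Write $G^{aa}(x)=\mathbb E[\sigma_0^a\sigma_x^a]$, and simply $G$ in the isotropic case.

**Proposition 6.1.** *For $\eta>0$ and large $\beta$, there is $L\le\ell(1+\eta)$ such that $G(x)\le Ce^{-2|x|_\infty/L}$ on all large tori.*

*Proof.* Let $\mu$ be any torus limit and let $\eta$ be small. We will obtain $L\le\ell(1+C\eta)$ with $C$ absolute.

**Step 1: the stiffness is small with overwhelming probability.** Let $B$ have side $b_0$, where $b_0+1$ is a power of $2$ comparable to $\ell(1)$. We claim that for large $\beta$,
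$$\mu(K(B)>3\eta\beta)\le e^{-\beta^2}.$$
Suppose that this fails along a sequence of $\beta$. By the chessboard estimate, along a sequence of tori the event holds in all $n$ blocks with probability at least $e^{-\beta^2n}$. Condition on this, average over translations and take an infinite volume limit. By (E2), we obtain a lattice symmetric $(1-\eta/2)$-regular family.

Tile a block, with a uniformly random offset, by cells $Q$ of side $\Lambda\ell(1-\eta)$. By (5.2) with $\Omega=T$, $K(B)$ is at most the average of $\mathbb E_BK(Q)$ plus $o(\beta)$. The conditioned measure is still Gibbs inside each block. So our family has $\mathbb EK(Q)\ge(3\eta-o(1))\beta$, which contradicts Theorem 1.4.

**Step 2: halving the stiffness.** Let $K\ge1/\beta$ and $b_0\le b\le e^{O(\beta)}$. Use the supremum norm profile with $r=\Lambda b$ and $\log(R/r)=1+C_1K$, where $C_1$ is a large constant. Put $\varepsilon=u(0)$. Let $B$ have side $\Lambda^3R$, and tile it by cells of side $b$.

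Call the boundary condition of $B$ *good* if, under $\mathbb E_B$, all cells satisfy $K(Q)\le K$ except with probability $e^{-\beta^{3/2}}$. All the variables below are bounded by $e^{O(\beta)}$, so this exceptional event contributes negligibly. We claim that $K(B)\le K/2$ for good boundary conditions.

Let $\mathcal G$ be generated by the spins outside the cells. For a cell $Q$ in the bulk, let $\zeta_Q=\mathbb E_B[j(\nabla u_{y,n})\mid\mathcal G]$, where $(y,n)$ is a fixed point of $Q$. The gradient of the profile is parallel to an axis. Lemmas 5.1 and 5.2 therefore give
$$\mathbb E_B|\zeta_Q|^2\le CK\|\nabla u\|_2^2\le CK\varepsilon/\beta .\tag{6.1}$$

Apply Lemma 5.3 with $U=T$, and with $\mathcal G_n$ generated by $\mathcal G$ and rows $n,n+1$. By (P1) and the last assertion of Lemma 5.2, the field $\zeta$ differs negligibly from $\zeta_Q$ on the cables of $Q$. Hence
$$T-\Xi/\varepsilon=-T\times\zeta_Q/\varepsilon$$
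up to an error whose mean square over $B$ is negligible. This error includes the walls and the complement of the bulk.

Since $\Xi$ is null, we may replace $T$ by $T-\Xi/\varepsilon$ in the definition of $k_{B,h}(T)$. Use half of $|\nabla G|^2$ to absorb the error, and the other half in (5.2). As $\zeta_Q$ does not depend on $h$, integration over $h$ gives
$$K^v(B)\le C\varepsilon^{-2}\max_Q\mathbb E_B\big[K^v(Q)|\zeta_Q|^2\big]+\text{negligible}\le\frac{CK^2}{\log(R/r)}+\text{negligible}.$$
The same holds for $K^h(B)$, and the claim follows for $C_1$ large.

Start from $K=3\eta\beta$ and iterate until $K\le1/\beta$. There are $O(\log\beta)$ steps. The logarithm of the side grows in total by at most $C\eta\beta+O(\sqrt\beta\log\beta)$. By Markov's inequality, each step multiplies the failure probability by at most $e^{2\beta^{3/2}}$. We end with a side $b\le\ell(1+C\eta)$ for which
$$\mu(K(Q)>1/\beta)\le e^{-\beta^2/2}.$$

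**Step 3: from the stiffness to the spins.** Let $r_k=4^k\Lambda b$ for $0\le k\le\eta\beta$, and let $B_k$ be the centred square of radius $3r_k$. Define good boundary conditions as above, with $K=1/\beta$. This notion is rotation invariant.

Let $F$ be a rotation equivariant $\mathbb R^3$-valued function of the spins within distance $r_k-1$ of the origin. Use the profile with radii $r_k$ and $2r_k$, divided by $u(0)$. By (2.1), $e_a\times\mathbb E_{B_k}F=\mathbb E_{B_k}[F\,j^a(\nabla u)]$. Condition the current on the spins on which $F$ depends, and argue as in (6.1). For good boundary conditions,
$$|\mathbb E_{B_k}F|\le C\beta^{-1/2}\|F\|_\infty .$$
Apply this to $F_0=\sigma_0$ and then to $F_{k+1}=\mathbf 1_{\text{good}}\,\mathbb E_{B_k}F_k$. With $L-1=4r_{\lfloor\eta\beta\rfloor}$, we find for $|x|_\infty=L-1$ that
$$G(x)\le(C\beta^{-1/2})^{\eta\beta}+e^{-\beta^2/4}\le e^{-100\beta}.$$
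Since $\mu$ was arbitrary, this holds up to a factor $2$ on all large tori.

**Step 4: Simon's inequality.** We recall the argument of [AS]. Let $D=\{|a|_\infty<L\}$ and $x\notin D$. Differentiate $\sigma_0^3\sigma_x^1$ along the rotation of the spins of $D$ in the $(1,3)$ plane, and integrate by parts. With (2.3), this gives
$$G(x)=\beta\sum_{a\in D,\;b\notin D,\;a\sim b}\mathbb E\big[\sigma_0^3\sigma_x^1(\sigma_a^3\sigma_b^1-\sigma_a^1\sigma_b^3)\big]\le\beta\sum_{a\in D,\;b\notin D,\;a\sim b} G(a)G(x-b).$$
By Step 3, $\beta\sum G(a)\le e^{-2}$. Iterating proves the proposition. $\square$

*Proof of Theorem 1.3.* The upper bounds follow from Proposition 6.1.

For the lower bounds, a torus limit has $\mathfrak h=0$, so $\mathbb E|A_{\ell(t)}\sigma|^2\to(1-t)^2$ for every $t<1$. Reflection positivity gives $G(ne_1)\le e^{-n/\xi}$, which forces $\xi\ge c\,\ell(t)$. By Lemma 4.1(b), the average over $[-\ell(t),\ell(t)]^2$ has the same limiting second moment. Hence $\chi\ge c\,\ell(t)^2$. $\square$

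### 6.2. Proof of the massive halves of Theorems 1.1 and 1.2.

Choose $L$ in Proposition 6.1 with $L^2\le e^{(4\pi+\eta/2)\beta}$. On a large torus, put $[G]=\sum_xe^{|x|_\infty/L}G(x)$. The isotropic planar model has $[G]\le CL^2$.

For the model (1.1), rotating all the spins in Step 4 gives
$$|G^{33}(x)-G^{11}(x)|=\beta|\lambda-1|\sum_{(a,b):\,a\sim b}\mathbb E[\sigma^3_0\sigma^3_a\sigma^1_b\sigma^1_x]\le\beta|\lambda-1|\sum_{(a,b):\,a\sim b}G^{33}(a)G^{11}(x-b).$$
Let $(G_-,G_+)$ be $(G^{11},G^{33})$ if $\lambda\ge1$, and $(G^{33},G^{11})$ otherwise. Differentiating in $\lambda$ and using (2.3) shows that $G_-\le G$. Therefore
$$[G_+]\le CL^2+C\beta|\lambda-1|L^2\,[G_+].$$
As $\beta|\lambda-1|L^2\to0$, this proves Theorem 1.1(i).

In the layered model, isotropy and (2.3) give
$$\operatorname{Cov}(\sigma_0^1\sigma_x^1,\sigma_a\cdot\sigma_b)=3\operatorname{Cov}(\sigma_0^1\sigma_x^1,\sigma^3_a\sigma^3_b)+\mathbb E[\sigma^1_0\sigma^1_a\sigma^3_b\sigma^3_x]+\mathbb E[\sigma^1_0\sigma^1_b\sigma^3_a\sigma^3_x]\le G(a)G(x-b)+G(b)G(x-a).$$
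Hence $\frac d{dJ}[G]\le C\beta[G]^2$. So $[G]\le CL^2$ as long as $\beta JL^2$ is small. $\square$

## 7. The ordered phases

### 7.1. Weakly coupled layers.

Write $J=\ell(\tau_\beta)^{-2}$. Along any sequence $\beta\to\infty$, we may assume that $\tau_\beta\to\tau<1$. Let $S_\ell$ be the average of $\sigma$ over $[-\ell,\ell]^2$ in one layer, and let $\hat\alpha$ be its Fourier multiplier. By Gaussian domination, the nonzero Fourier modes contribute to $\mathbb E|S_\ell|^2$, in the infinite volume limit, at most
$$\frac C\beta\int_{[-\pi,\pi]^3}\frac{|\hat\alpha(p)|^2\,dp\,dq}{|p|^2+Jq^2}\le\frac C\beta\Big(1+\log_+\frac1{\ell^2J}\Big).$$
If $\tau=0$, the same bound for a single spin is $o(1)$, and the model is ordered.

Otherwise, take $0<t<\tau$. The law of one layer has density at most $e^{4\beta J|\mathbb T|}$ with respect to the planar model. By (E2), its limits are $t'$-regular for every $t'<\tau$. Theorem 1.4 and Lemma 4.1(b) give $\mathbb E|S_{\ell(t)}|^2\to(1-t)^2$.

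The zero mode thus carries at least $(1-t)^2-C(\tau-t)-o(1)$, which is positive for $t$ close to $\tau$. This completes the proof of Theorem 1.2. $\square$

### 7.2. The easy axis.

We prove Theorem 1.1(ii). By (2.3), $G^{33}$ increases with $\lambda$. So we may assume that $\delta=\lambda-1=\ell(\tau)^{-2}$ for a fixed $\tau\in(0,1)$.

Fix a small $p>0$ depending on $\tau$, and then a much smaller $\gamma>0$. Tile the torus by $n$ closed dyadic blocks of side $L\asymp\ell(\tau+\gamma)$. Call a block *good* if the averages of $\sigma^3$ along its four sides have the same sign and modulus at least $(1-\tau)/2$.

**Claim 7.1.** *For large $\beta$ and all large tori, the probability that no block is good is at most $p^n$.*

Adjacent good blocks share a side, and so have the same sign. Given the claim, the chessboard estimate and the Peierls argument show that any two blocks are good with the same sign with probability at least $1-Cp$. For small $p$, their side averages are then uniformly positively correlated. Since $G^{33}\ge0$, the model is ordered.

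*Proof of Claim 7.1.* Suppose that the claim fails along a sequence of $\beta$, each time for infinitely many tori. Let $\mathbb E'$ be the expectation given that no block is good, averaged also over a uniformly chosen block and a uniformly chosen point $x$ in it. Constants may now depend on $p$ and $\tau$, but not on $\gamma$.

Seen from $x$, any infinite volume limit has $\mathfrak h\le C/L^2+4\beta\delta$ by (E2). So Theorem 1.4 applies with $t=\tau-\gamma$ to $S=A_{\ell(t)}\sigma(x)$.

**Step 1: each block has a single direction.** Let $\bar S$ be the average of $\sigma$ along a given side of the block. Outside a vanishing fraction of the points $x$, the weights defining $S-\bar S$ are the divergence of a flow in the block with energy at most $C\log(L/\ell(t))\le C\gamma\beta$. Gaussian domination, integrated against independent Gaussian coefficients, gives
$$\mathbb E\exp\Big(\frac c\gamma\sum_{\text{blocks}}|S-\bar S|^2\Big)\le2^n$$
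for each such position of $x$. By Jensen's inequality, $\mathbb E'|S-\bar S|^2\le C\gamma+o(1)$.

**Step 2: this direction leans towards the axis.** Let $\phi$ be a fixed smooth function with values in $[0,1]$, rescaled to the block and vanishing on its boundary. Rotate each $\sigma_y$ about $e_2$ by the angle $\pm\phi(y)$. Averaged over the two signs, the exponent in (1.1) increases by
$$D_1=\beta\delta\sum_{y\sim z}\sin\phi(y)\sin\phi(z)\,(\sigma^1_y\sigma^1_z-\sigma^3_y\sigma^3_z)+O(\beta).$$
Define $D_2$ in the same way by rotating about $e_1$.

These rotations preserve the reference measure. So, as in [Pfi], Cauchy–Schwarz gives $\mathbb E\exp\sum_{\text{blocks}}D_j\le1$ for each of the $2^n$ choices of one index $j$ per block. Summing over these choices and using Jensen's inequality, we get $\mathbb E'[\max(D_1,D_2,0)]\le C$, where we also allow a block to be left unrotated, at the price of replacing $2^n$ by $3^n$.

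Divide this bound by $\beta\delta L^2$, and note that $\delta L^2\to\infty$. Neighbouring spins differ by $o(1)$ in $L^2$, by Proposition 3.1. Theorem 1.4 and Step 1 then yield
$$\mathbb E'\max_{j=1,2}\big((\bar S^j)^2-(\bar S^3)^2\big)_+\le C\sqrt\gamma+o(1),\qquad\mathbb E'\big||\bar S|-(1-\tau)\big|\le C\sqrt\gamma+o(1).$$
Up to errors which vanish in probability with $\gamma$, we thus have $|\bar S^3|\ge(1-\tau)/\sqrt3$, and the four side averages agree. For small $\gamma$, the chosen block is therefore good with positive probability. This contradicts the conditioning. $\square$
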